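\documentclass[a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\bt}{\mathbf t}
\begin{document}
\title{\textbf{Twin Lagrangian fibrations on compact Calabi-Yau manifolds}}
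\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Leung and Yau predicted that the mirror of an elliptic Calabi-Yau manifold carries two Lagrangian fibrations whose fibers meet cleanly in codimension one. Leung and Li verified this for open manifolds with a Hamiltonian torus action. We construct such fibrations on compact Calabi-Yau manifolds of every dimension, assuming only a degeneration whose monodromy is mirror to an elliptic fibration. They are continuous, smooth outside a discriminant of codimension two, and have the predicted fiber classes. The main step shows that every polarized Calabi-Yau degeneration has a limit with a torus action whose general orbits have the dimension of the essential skeleton. For projective K3 surfaces we determine the possible fiber classes, and show that singular fibers worse than nodal ones are unavoidable.
\end{abstract}

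\section{Introduction}

\subsection{Background}
In the picture of Strominger, Yau and Zaslow \cite{syz}, a Calabi-Yau manifold $Y$ is fibered by Lagrangian tori, and the points of its mirror $Y^\vee$ are fibers equipped with local systems. If $Y^\vee$ has an elliptic fibration $\rho$, the line bundles on the fibers of $\rho$ form a second family of point-like objects. Leung and Yau \cite{ly} argued from this that $Y$ should have a second Lagrangian fibration, meeting the first cleanly in codimension one. They called the pair a \textit{twin Lagrangian fibration}.

Leung and Li \cite[Theorem 1.1]{ll} established the prediction for the complement of a divisor $\{w=-1\}$ in a toric Calabi-Yau $n$-fold. There $T^{n-1}$ acts with moment map $\mu$, and the two fibrations are
\begin{equation}\label{eq:ll}
(\log|w+1|,\mu)\quad\text{and}\quad(\arg(w+1),\mu).
\end{equation}
The first of these is due to Goldstein and Gross \cite{go,gr}. Leung and Li also treated affine conic bundles, building on \cite{aak}. Both constructions start from a Hamiltonian torus action, which a compact Calabi-Yau manifold does not have.

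We know of no general existence theorem in the compact case, even for one global fibration. For maximal degenerations, Fern\'andez de Bobadilla and Pe\l ka \cite{fp} construct Lagrangian torus fibrations on a large region. Y.~Li \cite{li}, using work of Blum and Liu \cite{bl}, obtains special Lagrangian ones on a region of almost full volume. Global fibrations are known for K3 surfaces (see \cite{cg}) and in particular families \cite{ru}. Evans and Mauri \cite{em} gave evidence that one should expect continuous fibrations with discriminant of codimension two.

To state the compact problem we need to recognize the mirror of an elliptic fibration. Let $H$ be an ample class on the base of $\rho$. The monodromy part of mirror symmetry (see \cite{mo}, and \cite{do,dht} for fibrations) asks for a degeneration of $Y$, with monodromy logarithm $N$, and an isomorphism
\begin{equation}\label{eq:mirror}
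\Psi:\bigoplus_jH^{j,j}(Y^\vee)\longrightarrow H^n(Y,\C),\qquad\Psi(\rho^*H\cup\cdot\,)=N\Psi(\cdot).
\end{equation}
Since the base of $\rho$ has dimension $n-1$, this forces $N^{n-1}\neq0=N^n$. We show that this condition alone produces a twin Lagrangian fibration.

\subsection{Statement of the results}
A \textit{degeneration} is a smooth projective family $\cY^\circ\to C\setminus\{0\}$ over a punctured algebraic curve, with a relatively ample line bundle $\cL$, whose fibers are connected $n$-folds with trivial canonical bundle. We take $n\geq2$. We write $Y$ for a fiber near $0$, $\omega$ for any K\"ahler form in $c_1(\cL|_Y)$, and $N$ for the logarithm of the unipotent part of the monodromy on $H^n(Y,\Q)\cong H_n(Y,\Q)$.

\begin{definition}\label{def:fib}
A Lagrangian torus fibration on $Y$ is a continuous surjection $\pi:Y\to B$ onto a compact $n$-dimensional polyhedron, with a closed subpolyhedron $\Delta$ of dimension at most $n-2$, such that:
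\begin{itemize}
\item[(i)] $B_0=B\setminus\Delta$ is a connected manifold, over which $\pi$ is a smooth bundle of Lagrangian tori (the regular fibers), and $\pi^{-1}(\Delta)$ has measure zero;
\item[(ii)] every fiber $\Phi$ has $\check H^j(\Phi,\Q)=0$ for $j>n$, and $\omega$ is exact near $\Phi$.
\end{itemize}
Two such fibrations form a twin Lagrangian fibration of index $d$ if, on the union of the regular fibers of either one, the fibers of the other form a smooth Lagrangian foliation, and the tangent spaces of the two foliations meet in dimension $n-d$.
\end{definition}

Thus a regular fiber of either map meets every fiber of the other cleanly, as required in \cite{ll}. Condition (ii) is a weak form of the Lagrangian condition for singular fibers.

\begin{theorem}\label{thm:main}
Suppose $N^{n-1}\neq0=N^n$. Then $W=\im N^{n-1}$ is a plane, and for every line in $W$ there is a Lagrangian torus fibration on $(Y,\omega)$ whose regular fibers have Maslov class zero and homology class spanning that line. The fibrations for any two distinct lines form a twin Lagrangian fibration of index one.
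\end{theorem}

Under (\ref{eq:mirror}), $W\otimes\C$ is spanned by the images of a point and of a fiber of $\rho$. This gives the existence statement of Leung and Yau.

\begin{corollary}
If $Y$ is mirror to an elliptic Calabi-Yau manifold in the sense of (\ref{eq:mirror}), then $Y$ has a twin Lagrangian fibration of index one. If $\Psi$ sends a point and an elliptic fiber to multiples of rational classes, the two fiber classes can be taken proportional to these images.
\end{corollary}

The missing torus action is found on a limit of $Y$. The next theorem makes no assumption on $N$.

\begin{theorem}\label{thm:torus}
Let $r$ be the dimension of the essential skeleton of a degeneration. After a finite base change, the degeneration extends to a flat projective family whose central fiber $Z$ is semi-log canonical with trivial dualizing sheaf. A torus acts on the polarized variety $Z$, and its general orbit in every irreducible component has dimension $r$.
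\end{theorem}

The family we use is the multi-degeneration of Blum and Liu \cite{bl}, which goes back to work in K-stability \cite{xz}. What we add is a choice of valuations for which the orbits are large on \textit{every} component. When $r=n-1$, the reduced spaces of $Z$ are elliptic curves, and two families of parallel circles on them replace the circles and rays in (\ref{eq:ll}). When $r=n$, $Z$ is a union of toric varieties, and the same proof gives a symplectic form of the SYZ conjecture.

\begin{theorem}\label{thm:max}
If $N^n\neq0$, then $(Y,\omega)$ has a Lagrangian torus fibration whose regular fibers have Maslov class zero and homology class spanning $\im N^n$.
\end{theorem}

In Section \ref{sec:floer} we prove a converse: every twin Lagrangian fibration comes from local torus actions. We also compute the family Floer sheaves chart by chart, where \cite{ll} computes their supports. Two applications follow.

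\begin{theorem}\label{thm:app}
\begin{itemize}
\item[(1)] Every smooth Calabi-Yau complete intersection of dimension $n\geq2$ in projective space, such as the quintic threefold, has a twin Lagrangian fibration of index one for the Fubini-Study form.
\item[(2)] Let $(Y,\omega)$ be a K3 surface with an integral K\"ahler class. Two independent classes in $H_2(Y,\Q)$ are proportional to the fiber classes of a twin Lagrangian fibration of index one if and only if they span an isotropic plane on which $\omega$ vanishes. Neither fibration can be an almost toric fibration over $S^2$ with only nodal singularities.
\end{itemize}
\end{theorem}

\paragraph{Remark} Our Floer theory concerns the uncorrected mirror. We do not construct the instanton corrected mirror of a compact $Y$, so the comparison with $\rho$ on an algebraic mirror $Y^\vee$ is only the cohomological one above. We do not claim that the fibers are special for the Ricci-flat metric, or that $B$ is a sphere.

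\subsection{Arrangement of this paper}
Section \ref{sec:deg} proves Theorem \ref{thm:torus}. Section \ref{sec:con} constructs the fibrations, and Section \ref{sec:twin} completes the proofs of Theorems \ref{thm:main} and \ref{thm:max}. Section \ref{sec:floer} treats family Floer theory, and Section \ref{sec:app} proves Theorem \ref{thm:app}.

\section{Degenerations with torus actions}\label{sec:deg}

\subsection{The essential skeleton}
We may pass to a finite cover of $C$, shrink $C$, and replace $\cL$ by a multiple. So let $C$ be affine, with an \'etale function $t$ vanishing only at $0$. By \cite{fu,nx} we may assume that $\cY^\circ$ extends to a $\Q$-factorial projective model $\cY\to C$ with reduced fiber $\cY_0$, that $(\cY,\cY_0)$ is dlt, and that there is a rational $(n+1)$-form $\Omega$ with divisor $-\cY_0$. We extend $\cL$ to a line bundle on $\cY$ and put $R_m=H^0(\cY^\circ,m\cL)$.

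The lc places of $(\cY,\cY_0)$ are the valuations that are monomial at the generic point of a stratum of $\cY_0$. Those with $v(t)=1$ form the \textit{essential skeleton} $\Sk$, a finite union of simplices, one for each stratum. Let $r=\dim\Sk$, and let $W_\bullet$ be the monodromy weight filtration on $H^n(Y,\Q)$.

\begin{lemma}\label{lem:hodge}
For $j\in\{n-1,n\}$, we have $r=j$ if and only if $N^j\neq0=N^{j+1}$. In that case $\im N^r=W_{n-r}$, and its dimension is $2$ if $r=n-1$ and $1$ if $r=n$.
\end{lemma}
\begin{proof}
Suppose the line $F^n$ in the limit mixed Hodge structure has weight $n+i$. By \cite{sch}, the squared norm of a generator of the canonical extension of $F^n$ grows like $|\log|t||^i$. By \cite[Theorem A]{bj} the exponent of the logarithm is $r$, so $i=r$. The only Hodge types of weight at least $2n-1$ are $(n,n)$, $(n,n-1)$ and $(n-1,n)$, and these come from $F^n$ and its conjugate. The lemma now follows from the definition of $W_\bullet$.
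\end{proof}

We need a standard Izumi type estimate; compare \cite{bfj}.

\begin{lemma}\label{lem:izumi}
There is an $M$ such that $|v(s)-v'(s)|\leq Mm$ for all $v,v'\in\Sk$ and all nonzero $s\in R_m$.
\end{lemma}
\begin{proof}
Take a log resolution that is an isomorphism at the generic points of the strata. Let $\sum e_jF_j$ be its central fiber, and let $A$ be a very ample divisor. Write $\mathrm{div}(s)=\sum a_jF_j+G$ with $G$ effective and horizontal. The numbers $G\cdot F_j\cdot A^{n-1}$ are nonnegative, and their sum with weights $e_j$ is $O(m)$. Hence $\sum_i a_iF_i\cdot F_j\cdot A^{n-1}=O(m)$ for all $j$. By Zariski's lemma $a_j=ae_j+O(m)$ for some $a$. Also $v(G)$ is at most the multiplicity of $G$ at the center of $v$, and this is at most $G\cdot F_j\cdot A^{n-1}$ for any $F_j$ containing the center. So $v(s)=a+O(m)$, uniformly on $\Sk$.
\end{proof}

\subsection{The multi-degeneration}
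Fix an integer $p\geq1$. Let $v_0,\dots,v_k$ be all the points of $\Sk$ with barycentric coordinates in $\frac1p\Z$, numbered so that $v_0$ is a vertex. Then
\begin{equation}\label{eq:count}
k+1\geq\binom{p+r}{r},\qquad v_i=\ord_{D_i}/b_i,\qquad b_i\mid p,\qquad b_0=1.
\end{equation}
By \cite[Corollary 1.4.3]{bchm} there is a $\Q$-factorial model $\cY'\to\cY$ with central fiber $\sum b_iD_i$. Define
\begin{equation}
\cR=\bigoplus_{m\geq0}\ \bigoplus_{a\in\Z^k}H^0\Big(\cY',m\cL-\sum_{i\geq1}a_iD_i\Big)\,t_1^{-a_1}\cdots t_k^{-a_k},\qquad t_0=t\prod_{i\geq1}t_i^{-b_i}.
\end{equation}
The part with $m=0$ is the coordinate ring of $S=\{t=\prod t_i^{b_i}\}\subset C\times\C^{k+1}$, which is \'etale over $\C^{k+1}$. The torus $T=\{\prod t_i^{b_i}=1\}\subset(\C^*)^{k+1}$ acts on $\cR$. Its character lattice is $\Z^{k+1}/\Z b$. Let $\cZ=\mathrm{Proj}\,\cR$, graded by $m$, and let $Z$ be its fiber over the origin of $S$. Over $\{t\neq0\}$, $\cZ$ is $\cY^\circ\times T$. The following is essentially contained in \cite{bl}. We prove the form that we use.

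\begin{proposition}\label{prop:bl}
The ring $\cR$ is finitely generated, and $\cZ\to S$ is flat along $Z$. The fiber $Z$ is connected, reduced, Gorenstein and semi-log canonical. Its dualizing sheaf is generated by the $T$-invariant residue $\Omega_Z$ of $\widetilde\Omega=\Omega\wedge d\log t_1\wedge\dots\wedge d\log t_k$.
\end{proposition}
\begin{proof}
Every homogeneous element is a monomial in $t_0,\dots,t_k$ times an element $s\prod t_i^{-a_i}$ with $\ord_{D_0}s=0$ and $a_i=\ord_{D_i}s$. By Lemma \ref{lem:izumi}, the latter has $|a_i|\leq pMm$. The corresponding divisors lie in a rational polyhedral cone spanned by divisors that are big over $C$. For small $\delta>0$, the pair $(\cY',\sum(1-\delta b_i)D_i)$ is klt with trivial log canonical class. So a small multiple of each big divisor is an adjoint divisor, with a klt boundary containing a common ample divisor. Finite generation follows from \cite[Corollary 1.1.9]{bchm}.

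With the convention $a_0=0$, define valuations
\[\tilde v_i\Big(\sum_a s_a\prod_j t_j^{-a_j}\Big)=\min_a(\ord_{D_i}s_a-a_i).\]
Then $\tilde v_i(t_j)=\delta_{ij}$, and $\cR$ is the subring of $\cR[1/t]$ on which all $\tilde v_i$ are nonnegative. So $\cR$ is normal, and $H_i=\{t_i=0\}$ is a prime Cartier divisor on $\cZ$ with valuation $\tilde v_i$.

The form $\widetilde\Omega$ trivializes the log canonical class of the dlt pair
\begin{equation}\label{eq:product}
(\cY,\cY_0)\times(\PP^1,0+\infty)^k,
\end{equation}
and each $\tilde v_i$ is an lc place of this pair. Hence $\widetilde\Omega$ has divisor $-\sum H_i$ on $\cZ$, and $(\cZ,\sum H_i)$ is crepant birational to (\ref{eq:product}), in the sense that log discrepancies agree. In particular it is lc. Since $\sum H_i$ is Cartier and its complement is smooth, $\cZ$ is klt, hence Cohen-Macaulay.

Now apply adjunction to $H_0,\dots,H_k$ in turn \cite[Theorem 2.3]{ko23}. At each stage the intersection is Gorenstein and semi-log canonical, with the remaining $H_i$ as boundary. So $t_0,\dots,t_k$ is a regular sequence along $Z$, and $Z$ has the stated properties. It is connected because $S$ is normal and the general fiber is connected.
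\end{proof}

\subsection{The dimension of the orbits}
Theorem \ref{thm:torus} follows by restricting $\cZ$ to a curve $t_i=\lambda^{\alpha_i}$ and using the next result.

\begin{theorem}\label{thm:rank}
For $p$ sufficiently large, $T$ acts on every component $V$ of $Z$ through an $r$-dimensional quotient $T_V$. Moreover $V$ is equivariantly birational to $E_V\times T_V$, where $E_V$ is a stratum of $\cY_0$ of dimension $n-r$, and
\begin{equation}\label{eq:form}
\Omega_Z|_V=\eta_V\wedge d\log x_1\wedge\dots\wedge d\log x_r.
\end{equation}
Here $x_1,\dots,x_r$ is a basis of characters of $T_V$, and $\eta_V$ is the residue of $\Omega$ on $E_V$, up to sign.
\end{theorem}
\begin{proof}
Let $M_V$ be the lattice of weights of semi-invariant rational functions on $V$. Its rank $r_V$ is the dimension of a general orbit. Let $\widetilde M\subset\Z^{k+1}$ be its preimage.

Since $Z$ is reduced, $t_0,\dots,t_k$ are regular parameters in the local ring $\mathcal O$ of $\cZ$ at the generic point of $V$. For $\alpha\in\R^{k+1}_{\geq0}$ with $\langle b,\alpha\rangle=1$, let $\tilde w_\alpha$ be the monomial valuation of $\mathcal O$ with weights $\alpha$, and let $w_\alpha$ be its restriction to $\C(\cY)$. Then $\tilde w_\alpha$ is an lc place of (\ref{eq:product}), so it is monomial along a stratum of that pair. Hence $w_\alpha\in\Sk$. At the $i$th vertex $\alpha^i$ of the simplex of weights, we have $w_{\alpha^i}=v_i$.

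Choose a homogeneous element of $\cR$ of degree $m_0>0$ that does not vanish on $V$, and let $s_0\in R_{m_0}$ be its coefficient. We claim:
\begin{itemize}
\item[(a)] for each $\kappa\in\widetilde M$ there is a $g\in\C(\cY)^*$ with $w_\alpha(g)=\langle\kappa,\alpha\rangle$ for all $\alpha$;
\item[(b)] for each $g\in\C(\cY)^*$, the function $\alpha\mapsto w_\alpha(g)$ is piecewise linear with slopes in $\widetilde M$;
\item[(c)] for each nonzero $s\in R_m$, the function $\alpha\mapsto w_\alpha(s)-\frac m{m_0}w_\alpha(s_0)$ is concave.
\end{itemize}
For (a), lift a semi-invariant function on $V$ of weight $-\kappa$ to a semi-invariant unit $h\in\mathcal O$, and take $g=h\bt^\kappa$. For (b), write $g=h/h'$, where $h,h'\in\mathcal O$ are semi-invariant of the same weight. The function $\tilde w_\alpha(h)$ is the minimum of $\langle\kappa,\alpha\rangle$ over the vertices $\kappa$ of the Newton polyhedron of $h$. The coefficient of $\bt^\kappa$ at a vertex is a nonzero semi-invariant function on $V$. So all the vertices for $h$ and $h'$ lie in one coset of $\widetilde M$, which gives (b). For (c), note that $s^{m_0}/s_0^m$ is a Laurent monomial in the $t_i$ times an element of $\mathcal O$.

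Next we fix constants that do not depend on $p$ or $V$. Choose a finite set $\mathcal G\subset\C(\cY)^*$ containing local equations for the components of $\cY_0$ at the generic point of every stratum. The map $v\mapsto(v(g))_{g\in\mathcal G}$ is injective on each simplex, hence finite-to-one on $\Sk$. Write every $g\in\mathcal G$ as $s/s'$ with $s,s'\in R_{m_1}$, and fix an integer $\ell>12Mm_1$. We may assume $r\geq1$ in what follows. Take $p$ so large that
\begin{equation}\label{eq:p}
\binom{p+r}{r}>(p\ell)^{r-1}.
\end{equation}

Suppose $r_V<r$. The vectors $p(\alpha^i-\alpha^0)$ are integral and annihilate $b$, so they define elements of $\mathrm{Hom}(M_V,\Z)$. By (\ref{eq:count}) and (\ref{eq:p}), two of them are congruent modulo $p\ell$. Thus, for some $i\neq j$, the vector $\xi=(\alpha^j-\alpha^i)/\ell$ takes integer values on $\widetilde M$. Consider the path $\sigma\mapsto w_{\alpha^i+\sigma\xi}$ in $\Sk$, for $0\leq\sigma\leq\ell$. Its endpoints are distinct, so by (b) $\xi$ is nonzero on $\widetilde M$. By (a) the path is injective.

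For $s\in R_{m_1}$, the function in (c) is concave along this path, and its oscillation is at most $2Mm_1$ by Lemma \ref{lem:izumi}. On the middle third of the path, its slope is therefore at most $6Mm_1/\ell<1/2$ in absolute value. So for every $g=s/s'\in\mathcal G$, the slope of $w_{\alpha^i+\sigma\xi}(g)$ there has absolute value less than $1$. By (b) this slope is an integer, so it is zero. The middle third thus lies in one fiber of a finite-to-one map, contradicting injectivity. Hence $r_V\geq r$.

Finally, take $\alpha$ with $\Q$-linearly independent coordinates. By (a) and (b), $w_\alpha$ has rational rank $r_V+1$. Since $w_\alpha\in\Sk$, we get $r_V=r$, and $w_\alpha$ is monomial with independent weights along a stratum $E_V$ of codimension $r+1$. The valuation $\tilde w_\alpha$ is monomial along $E_V\times\{0\}\subset\cY\times\C^k$, with $r+1+k$ weights spanning a group of rank $k+1$. So its residue field $\C(V)$ equals $\C(E_V)(x_1,\dots,x_r)$, where the $x_j$ are a basis of the monomials of value zero. The torus fixes $\C(E_V)$ and acts on the $x_j$ by independent characters. The residue of $\widetilde\Omega$ along a quasi-monomial lc place is independent of the model, up to sign. Computing it on $\cZ$ and on $\cY\times\C^k$ gives (\ref{eq:form}).
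\end{proof}

\section{Construction of Lagrangian fibrations}\label{sec:con}
In this section $r=n-1$, and $p$ is as in Theorem \ref{thm:rank}. Homogeneous generators of a Veronese subring of $\cR$ embed $\cZ$ in $\PP\times S$, where $T$ acts diagonally on the projective space $\PP$. The maximal compact subgroup $T_\R$ preserves the Fubini-Study form $\omega_\FS$. Let $\mu$ be its moment map.

\subsection{The central fiber}
Each $E_V$ is a minimal stratum of a dlt pair. So it is a smooth curve, on which $\eta_V$ has neither zeros nor poles, and it has genus one. Let $\overline V$ be the normalization of $V$, let $q:\overline V\dashrightarrow E_V$ be the projection, and let $P_V=\mu(V)$. This is a polytope of dimension $r$.

We recall the structure of polarized varieties of complexity one \cite{ah,is}. The sections on $\overline V$ of degree $m$ and weight $mu$ form the space $H^0(E_V,\lfloor m\mathfrak D(u)\rfloor)$. Here $\mathfrak D(u)$ is a divisor on a finite nonempty set $\Xi_V\subset E_V$, whose coefficients are concave piecewise linear functions of $u\in P_V$. Its degree is positive outside a union $P_V^0$ of proper faces, and is zero on $P_V^0$. By the Kempf-Ness theorem the reduced spaces are GIT quotients, and an irrational level has the same quotient as a suitable nearby rational one. Therefore, in $\overline V$:
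\begin{itemize}
\item if $u\in P_V^0$, then $\mu^{-1}(u)$ is a single $T_\R$-orbit;
\item otherwise $q$ is regular along $\mu^{-1}(u)$ and identifies $\mu^{-1}(u)/T_\R$ with $E_V$;
\item if $u$ is an interior point, the part of $\mu^{-1}(u)$ over $E_V\setminus\Xi_V$ lies in the open subset $(E_V\setminus\Xi_V)\times T_V$.
\end{itemize}

For each facet $F\not\subset P_V^0$, the set $G=\mu^{-1}(F)\subset\overline V$ is a normal prime divisor. It is birational to $E_V\times T_G$, where $T_G$ is a quotient of $T_V$ of dimension $r-1$. These are exactly the invariant divisors dominating $E_V$. By (\ref{eq:form}) they are the poles of $\Omega_Z$, that is, the components of the conductor. The variety $Z$ is the quotient of $\bigsqcup\overline V$ by the equivalence relation generated by an involution $\tau$ of $\bigsqcup G$, and $\tau$ changes the sign of the residue of $\Omega_Z$ \cite[Section 5.1]{ko13}.

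Write $\tau(G)=G'\subset\overline{V'}$. Since $\tau$ is equivariant and preserves $\mu$, it induces an isomorphism $\tau_G:E_V\to E_{V'}$, and $F\cap P_V^0=F\cap P_{V'}^0$. Contracting the residues with the vector fields of the action gives $\tau_G^*\eta_{V'}=\pm\eta_V$, with the minus sign if $G'=G$. Now $Z$ is connected in codimension one. So we can identify every $(E_V,\eta_V)$ with one curve $(E,dz)$, where $E=\C/\Lambda$, and then
\begin{equation}\label{eq:glue}
\tau_G(z)=\pm z+\mathrm{const}.
\end{equation}
Thus $Q=Z/T_\R$ is obtained from $\bigsqcup P_V\times E$ by collapsing $\{u\}\times E$ for $u\in P_V^0$, and gluing $(u,z)$ to $(u,\tau_Gz)$ for $u\in F$.

For primitive $\gamma\in\Lambda$, the maps (\ref{eq:glue}) descend to the circle $S_\gamma=\C/(\Lambda+\R\gamma)$. Let $B_\gamma$ be obtained from $\bigsqcup P_V\times S_\gamma$ by the same identifications, and let $h_\gamma:Q\to B_\gamma$ be the induced map.

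\begin{lemma}\label{lem:base}
$B_\gamma$ is a compact polyhedron of dimension $n$. Each fiber of $h_\gamma$ lies in one level of $\mu$, and is a point or the image of finitely many straight circles.
\end{lemma}
\begin{proof}
Fix $u\in P_V\setminus P_V^0$. Consider the automorphisms of $E$ obtained by composing maps $\tau_G$ along a chain of facets containing $u$, from $V$ back to $V$. They form a group. Its orbits are finite, because normalization is a finite map. By (\ref{eq:glue}) the group is therefore finite. It depends only on which facets contain $u$. So the relation defining $B_\gamma$ is a finite union of closed semialgebraic sets, and its classes are finite away from the collapsed circles. The quotient is semialgebraic by \cite{br}, hence triangulable.
\end{proof}

\subsection{A normal form along the double locus}
Choose finite sets $\Xi_G\supset\Xi_V$ with $\tau_G(\Xi_G)=\Xi_{G'}$, containing the fixed points of $\tau_G$ when $G'=G$. We will enlarge them finitely many times. Put
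\begin{equation}
G^\circ=(E\setminus\Xi_G)\times T_G,\qquad\widetilde\Gamma=\bigsqcup G^\circ,\qquad\Gamma=\widetilde\Gamma/\tau\subset Z.
\end{equation}
A dense invariant open subset of $G$ contains $G^\circ$ once $\Xi_G$ is large enough. So we may assume that $G^\circ\times\C$ is open in $\overline V$, with a semi-invariant coordinate $x$ on $\C$. We may also assume that, near each of its components, $\Gamma$ has the neighborhood
\begin{equation}\label{eq:node}
\{(\zeta,x,y)\in\widetilde\Gamma\times\C^2:xy=0\}/\iota,\qquad\iota(\zeta,x,y)=(\tau\zeta,y,x),
\end{equation}
in $Z$. For positive integers $\alpha_i$, let $\cX$ be the restriction of $\cZ$ to the curve $t_i=\lambda^{\alpha_i}$. Its fibers are denoted $X_\lambda$, so that $X_0=Z$.

\begin{lemma}\label{lem:normal}
For suitable $\alpha_i$ and $\Xi_G$, the identification (\ref{eq:node}) extends to a biholomorphism, preserving $\lambda$, between neighborhoods of $\Gamma$ in $\cX$ and in
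\begin{equation}\label{eq:model}
\{xy=\lambda^a\phi(\zeta)\}/\iota.
\end{equation}
On each $G^\circ$, $a$ is a positive integer and $\phi$ is a nowhere vanishing semi-invariant function.
\end{lemma}
\begin{proof}
Treat one component of $\Gamma$ at a time. After enlarging $\Xi_G$, the corresponding open set (\ref{eq:node}) is $\mathcal U\cap Z$, where $\mathcal U\subset\cZ$ is the affine open set on which some homogeneous element of $\cR$ is nonzero. The double cover in (\ref{eq:node}) is trivial, or is given by the square root of an invariant function on $E/\tau_G$. So it extends equivariantly over $\mathcal U$, after shrinking.

Choose \'etale coordinates on $\Gamma$ consisting of semi-invariant functions, and lift them to semi-invariants on $\mathcal U$. Lift $x$ to a semi-invariant on the double cover, and put $y=\iota^*x$. These functions embed an analytic neighborhood of $\widetilde\Gamma$ as a hypersurface in $\widetilde\Gamma\times\C^2\times S$, equivariantly for $T_\R$ and $\iota$. By flatness and the analytic division theorem, the hypersurface has a unique equation $xy=f(\zeta,x,y,\bt)$ in which no monomial of $f$ is divisible by $xy$. Uniqueness makes this equation global and equivariant. The same division can be done formally along $\widetilde\Gamma$, so the Taylor coefficients of $f$ are regular functions on $\widetilde\Gamma$. Also $f=0$ at $\bt=0$.

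Now apply the Morse lemma with parameters. Translate $w=(x,y)$ so that the critical point of $xy-f$ is at $w=0$. Taylor's formula gives $xy-f=w^{\mathsf T}Aw-\varphi(\zeta,\bt)$, where the symmetric matrix $A$ equals the constant matrix $A_0$ of the form $xy$ at $\bt=0$. Replace $w$ by $(A_0^{-1}A)^{1/2}w$. These changes are equivariant, and they are the identity at $\bt=0$. The equation becomes
\[xy=\varphi=\sum_\kappa\phi_\kappa(\zeta)\bt^\kappa,\]
with regular semi-invariant coefficients $\phi_\kappa$. We have $\varphi\neq0$, since the general fiber is smooth.

Choose $\alpha$ so that, for every $G$, the function $\langle\kappa,\alpha\rangle$ attains its minimum $a$ at a unique $\kappa$ with $\phi_\kappa\neq0$. Let $\phi$ be that coefficient, and add its zeros to $\Xi_G$. On $\cX$ we have $\varphi=\lambda^a\phi\cdot(1+O(\lambda))$. Absorb a square root of the last factor into each of $x$ and $y$.
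\end{proof}

Over $G^\circ$, let $K$ be the subgroup of $(T_G)_\R\times S^1\times S^1$ that preserves the equation (\ref{eq:model}). It is a torus of dimension $r$, normalized by $\iota$. It acts freely on $X_\lambda$ for $\lambda\neq0$, and it acts on each of the two branches of $Z$ as the corresponding torus $(T_V)_\R$. Thus $K$ interpolates between the two actions.

\subsection{The collapsing map}
We pass from $Y$ to $Z$ by symplectic parallel transport, following Ruan \cite{ru} and Harada and Kaveh \cite{hk}. First we make the form $K$-invariant near $\Gamma$. This uses logarithmic cutoffs, a familiar device for normal crossings (compare \cite{tmz}). Normalize $d^c$ by $d^c\log|x|^2=d\arg x$, and fix a small $\epsilon>0$.

\begin{proposition}\label{prop:collapse}
There is a closed two-form $\omega'$ on $\cX\setminus\mathrm{Sing}\,Z$ with the following properties.
\begin{itemize}
\item[(1)] It tames the complex structure. It equals $\omega_\FS$ on the smooth locus $Z^{\mathrm{sm}}$, and is cohomologous to $\omega_\FS$ on $X_\lambda$ for $\lambda\neq0$.
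\item[(2)] Near $\Gamma$ it is $dd^c\bar\psi$, where $\bar\psi$ is a smooth $K$-invariant strictly plurisubharmonic function on a neighborhood of $\widetilde\Gamma$ in $\widetilde\Gamma\times\C^3$.
\item[(3)] The parallel transports $\Pi_\lambda:X_\epsilon\to X_\lambda$ converge uniformly, as $\lambda\downarrow0$, to a continuous surjection $c:X_\epsilon\to Z$. This map is a symplectomorphism over $Z^{\mathrm{sm}}$, and $c^{-1}(Z^{\mathrm{sm}})$ has full measure.
\end{itemize}
\end{proposition}
\begin{proof}
Measure lengths with $\omega_0=\omega_\FS+dd^c|\lambda|^2$. Let $\xi$ be the horizontal lift of $\partial_\lambda$ for $\omega_0$ over $(0,\epsilon]$. It is the shortest lift. Put $m(\lambda)=\max_{X_\lambda}|\xi|$. There is a semialgebraic arc $x(\lambda)\in X_\lambda$ along which the maximum is attained. Its velocity is also a lift, and a bounded semialgebraic arc has finite length. Hence $\int_0^\epsilon m<\infty$.

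On $\mathcal U\cap\cX$ we have $\omega_0=dd^c\psi$, where $\psi|_Z$ is $T_\R$-invariant and hence $K$-invariant. Extend $\psi$ to an $\iota$-invariant smooth function near $\widetilde\Gamma$ in $\widetilde\Gamma\times\C^3$. Adding a multiple of $|xy-\lambda^a\phi|^2$ makes it strictly plurisubharmonic. Let $\bar\psi$ be its average over $K$. Then $d^c(\bar\psi-\psi)$ pulls back to zero on both branches of $Z$. So at points of $\widetilde\Gamma$ it equals $\mathrm{Re}(g(\zeta)\,d\lambda)$ for some function $g$. The form
\[\beta=d^c(\bar\psi-\psi)-d\,\mathrm{Re}(g\lambda)\]
still pulls back to zero on the branches. It satisfies $|\beta|=O(R)$ locally in $\zeta$, where $R=|(x,y,\lambda)|$.

Take a locally finite partition of unity $f_j$ on $\Gamma$ with compact supports. Take cutoffs $\chi_j(R)$, equal to $1$ near $0$, supported in $R\leq\epsilon_j$, and satisfying $R|\chi_j'|\leq\epsilon_j$. Put $\chi=\sum f_j\chi_j$ and
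\[\omega'=\omega_0+d(\chi\beta)=(1-\chi)\omega_0+\chi\,dd^c\bar\psi+d\chi\wedge\beta.\]
Let $\Sigma_j=\{\zeta\in\mathrm{supp}f_j,\ R\leq\epsilon_j\}$. If the $\epsilon_j$ decrease fast enough, the $\Sigma_j$ accumulate only on $\overline\Gamma\setminus\Gamma$, and the term $d\chi\wedge\beta$ is as small as we like on each $\Sigma_j$. This gives (1) and (2). It also gives constants $C_j$, independent of how small the $\epsilon_j$ are, such that $|\omega'|\leq C_j$ and $\omega'(v,Jv)\geq|v|^2/C_j$ on $\Sigma_j$.

The horizontal lift for $\omega'$ is $\xi'=\xi+v$, with $v$ vertical. From $\omega'(\xi+v,Jv)=0$ we get $|v|\leq C_j^2|\xi|$ on $\Sigma_j$. Outside the $\Sigma_j$ we have $v=0$, and $\Sigma_j$ meets only the fibers with $|\lambda|\leq\epsilon_j$. Choose the $\epsilon_j$ so that $C_j^2\int_0^{\epsilon_j}m\leq2^{-j}$. Then $\max_{X_\lambda}|\xi'|$ is integrable, so $\Pi_\lambda$ converges uniformly.

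The field $\xi'$ extends smoothly across $Z^{\mathrm{sm}}$, because $\lambda$ is a submersion there. Flowing backwards shows that $c$ is a symplectomorphism over $Z^{\mathrm{sm}}$. In particular $c$ is onto. Since $Z$ is reduced and the family is flat, $Z^{\mathrm{sm}}$ and $X_\epsilon$ have the same volume.
\end{proof}

By Moser's theorem, $(X_\epsilon,\omega')$ is symplectomorphic to $(Y,\omega)$ after rescaling. We identify them from now on.

\subsection{Smoothing across the double locus}
Let $Z^\reg$ be the union of $\Gamma$ and the $r$-dimensional $T$-orbits. Put $Y^\reg=c^{-1}(Z^\reg)$ and $Q^\reg=Z^\reg/T_\R$. We call $\Gamma/T_\R$ the \textit{seam}.

An $r$-dimensional orbit lies over the interior of some $P_V$. It lies in $Z^{\mathrm{sm}}$, since the singular locus of $\overline V$ has dimension less than $r$. By (\ref{eq:form}), $q^*dz$ is the contraction of $\Omega_Z$ with the vector fields of the action, so it does not vanish along the orbit. Hence $q$ is an invariant submersion there, $T_V$ acts freely, and $(\mu,q)$ is a chart on $Q^\reg$.

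Near $\Gamma$, let $\bar\mu$ be the moment map of $K$ defined by $d^c\bar\psi$. On each branch of $Z$ it agrees with $\mu$ up to an affine isomorphism. The circle $(x,y)\mapsto(e^{i\theta}x,e^{-i\theta}y)$ acts on the two branches with opposite weights, so their images lie on opposite sides of a hyperplane. Thus $(\bar\mu,q)$ is a chart across the seam. With these charts $Q^\reg$ is a smooth manifold. The transition maps are affine on $\R^r$ and of the form (\ref{eq:glue}) on $E$.

Parallel transport near $\Gamma$ commutes with $K$ and preserves $\bar\mu$. The trajectories have uniformly short tails, so those ending near a given orbit in $\Gamma$ stay in the region (2) for all small $\lambda$. Therefore $Y^\reg$ is covered by open sets with free Hamiltonian actions of $r$-dimensional tori. These have the same orbits on overlaps, and their moment maps are the pullbacks of $\mu$ or $\bar\mu$. Let $Q_Y$ be the smooth orbit space. Then $c$ induces a map $\bar c:Q_Y\to Q^\reg$, which is a diffeomorphism away from the seam.

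\begin{lemma}\label{lem:smooth}
The map $\bar c$ is a homeomorphism. There is a homeomorphism $\Theta$ of $Q$ such that $\Theta\circ\bar c:Q_Y\to Q^\reg$ is a diffeomorphism. It can be chosen to preserve $\mu$, to be a diffeomorphism on each level in $Q^\reg$, and to be the identity outside any given neighborhood of the seam in $Q^\reg$.
\end{lemma}
\begin{proof}
We first show that $\bar c$ is a diffeomorphism on each level of $\bar\mu$, with continuous derivative along the levels. A smooth function invariant under the circle above is a smooth function of $\zeta,\lambda,|x|^2,|y|^2$ and $xy$. So on (\ref{eq:model}) we can write $\bar\psi=U(\zeta,\lambda,|x|^2,|y|^2)$ with $U$ smooth. Its partial derivatives $U_3,U_4$ in the last two variables are positive near $\widetilde\Gamma$. We may therefore use $I=|x|^2U_3$ and $I'=|y|^2U_4$ in place of $|x|^2$ and $|y|^2$. For real $\lambda>0$ we have $d\arg x+d\arg y=d\arg\phi$, so
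\begin{equation}\label{eq:reduced}
d^c\bar\psi=d^c_{\zeta,\lambda}U+I'\,d\arg\phi+(I-I')\,d\arg x.
\end{equation}
The moment map of the circle is $\nu=I-I'$. The equation of the model gives $II'=\lambda^{2a}g(\zeta,\lambda,I,I')$, with $g$ smooth and positive.

Write $(\nu,\lambda^a)=\varrho(\cos\vartheta,\sin\vartheta)$ and $I+I'=\varrho\sigma$. Then
\[\sigma^2=\cos^2\vartheta+4g\sin^2\vartheta.\]
By the implicit function theorem, $\sigma$ is a smooth function of $(\zeta,\lambda,\varrho,\vartheta)$, up to and including $\varrho=0$. For fixed $\nu$, both $\partial_\lambda\varrho$ and $\varrho\,\partial_\lambda\vartheta$ are bounded. Hence $I$ and $I'$ are $O(\varrho)$, and $\partial_\lambda I$ and $\partial_\lambda I'$ are bounded. The same bounds hold for all their $\zeta$-derivatives.

The quotient of a level of $\nu$ by the circle has coordinates $(\zeta,\lambda)$. Its reduced form is the exterior derivative of the first two terms of (\ref{eq:reduced}). The coefficients of this form are bounded, with all their $\zeta$-derivatives, uniformly in $\nu$. Its restriction to a slice of constant $\lambda$ is close to $\omega_\FS|_\Gamma$. Parallel transport follows the kernel of the form, so it is given by an equation $d\zeta/d\lambda=\xi_\nu(\zeta,\lambda)$ whose right side is uniformly bounded with all $\zeta$-derivatives.

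It follows that the maps $\zeta(\lambda_0)\mapsto\zeta(0)$ are open embeddings, bounded in $C^2$ together with their inverses. They depend continuously on $\nu$ in $C^0$, because $c$ is continuous. So they depend continuously on $\nu$ in $C^1$. Reducing by the rest of $K$ proves our first claim. It also shows that $\bar c$ is injective. Being proper and onto, $\bar c$ is a homeomorphism.

Now mollify the $E$-component of $\bar c$ near the seam, and patch the results by a partition of unity. This makes sense because the transition maps are affine. We obtain a smooth map $\bar c'$ such that $\Theta=\bar c'\circ\bar c^{-1}$ has the form $z\mapsto z+\delta$ on each level. We can arrange that $|d_z\delta|<1/2$, that $|\delta|$ is less than any given positive continuous function on $Q^\reg$, and that $\delta=0$ outside the given neighborhood. For $\delta$ small enough, $\Theta$ is injective, open and proper on each level. So $\bar c'$ is a diffeomorphism. If $\delta$ also tends to zero at $Q\setminus Q^\reg$, then $\Theta$ extends by the identity to a homeomorphism of $Q$.
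\end{proof}

\section{Twin Lagrangian fibrations}\label{sec:twin}
For primitive $\gamma\in\Lambda$, define
\begin{equation}
\pi_\gamma:\ Y\xrightarrow{\ c\ }Z\longrightarrow Q\xrightarrow{\ \Theta\ }Q\xrightarrow{\ h_\gamma\ }B_\gamma,\qquad\Delta_\gamma=h_\gamma(Q\setminus Q^\reg).
\end{equation}

\begin{proposition}\label{prop:twin}
Each $\pi_\gamma$ is a Lagrangian torus fibration. If $\gamma_\star\neq\pm\gamma$, then $\pi_\gamma$ and $\pi_{\gamma_\star}$ form a twin Lagrangian fibration of index one.
\end{proposition}
\begin{proof}
The set $Q\setminus Q^\reg$ is covered by the images of four kinds of sets:
\begin{itemize}
\item the sets $P_V^0\times E$, in which $E$ is collapsed;
\item the products of $E$ with faces of codimension at least two;
\item the sets $F\times\Xi_G$;
\item the products of $\Xi_V$ with the moment images of orbits of dimension less than $r$, which lie in finitely many hyperplanes.
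\end{itemize}
Each has image of dimension at most $n-2$ in $B_\gamma$.

The complement of $\Delta_\gamma$ is a manifold, over which $h_\gamma$ is a smooth circle bundle. Indeed, two half-spaces are glued at each point of the seam. When $G'=G$, a circle preserved by $\tau_G$ contains a fixed point, so it lies over $\Delta_\gamma$. The complement is connected because $Z$ is connected in codimension one.

The lines of direction $\gamma$ foliate each level in $Q^\reg$. By Lemma \ref{lem:smooth}, their preimages smoothly foliate $Y^\reg$. The leaves are preimages of curves in two-dimensional reduced spaces, so they are Lagrangian. By Lemma \ref{lem:base}, each fiber of $\pi_\gamma$ meets $Y^\reg$ in a submanifold that is a union of leaves. The regular fibers are compact leaves, hence tori. The foliations for $\gamma$ and $\gamma_\star$ meet exactly along the torus orbits, which have dimension $n-1$. Since $Y^\reg$ has full measure, this proves condition (i) and the twin property.

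For condition (ii), write a fiber as $\Phi=c^{-1}(\Phi_0)$. The set $\Phi_0\subset Z$ lies in one level of $\mu$. It is a union of finitely many $T_\R$-orbits and of the orbits over finitely many open smooth arcs. So it is a countable union of compact pieces of isotropic, hence totally real, submanifolds of $\PP$. It therefore meets any complex subvariety of dimension $i$ in a set of topological dimension at most $i$.

Parallel transport gives a proper map $Y\times[0,\epsilon]\to\cX|_{[0,\epsilon]}$ that is a homeomorphism over $(0,\epsilon]$. Hence $Rc_*\Q$ is the complex of nearby cycles. That complex is perverse after a shift by $n$, so $R^jc_*\Q$ is supported on a subvariety of dimension at most $n-j$. Thus $H^i(\Phi_0,R^jc_*\Q)=0$ for $i+j>n$. The Leray spectral sequence gives $\check H^j(\Phi,\Q)=0$ for $j>n$.

Finally, the image of $\Phi_0$ in the GIT quotient of $Z$ at its level is a finite union of points and arcs, in a projective variety of dimension at most one. Some hyperplane section of the quotient misses this image. So $\Phi_0$ lies in the complement of a hypersurface in $\PP$, where $\omega_\FS$ is exact. For small $\lambda$, the map $\Pi_\lambda$ carries a neighborhood of $\Phi$ into that complement. Hence $\omega$ is exact near $\Phi$.
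\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:hodge}, $r=n-1$ and $W=W_1$ is a plane. It remains to compute the Maslov class and the homology class of one regular fiber $L_\gamma$, since all regular fibers of $\pi_\gamma$ are isotopic through regular fibers. Choose $L_\gamma$ over an interior point $u\in P_V$ above which $\Theta$ is the identity, and over a straight circle that avoids $\Xi_V$.

By (\ref{eq:form}), $\Omega_Z$ has constant phase on $c(L_\gamma)$. As $\lambda\to0$, the tori $\Pi_\lambda(L_\gamma)$ converge smoothly to $c(L_\gamma)$, and the volume forms $\Omega_\lambda$ induced by $\widetilde\Omega$ converge to $\Omega_Z$. So the Maslov class is zero, and
\begin{equation}\label{eq:period}
\lim_{\lambda\downarrow0}\int_{\Pi_\lambda(L_\gamma)}\Omega_\lambda=\pm(2\pi i)^{n-1}\gamma.
\end{equation}

The torus $c(L_\gamma)$ lies in $O=(E\setminus\Xi_V)\times T_V\subset Z^{\mathrm{sm}}$. The restriction map from the limit mixed Hodge structure to $H^n(O)$ is a morphism of mixed Hodge structures \cite{sa}. The group $H^n(O)=H^1(E\setminus\Xi_V)\otimes H^{n-1}(T_V)$ has weights at least $2n-1$. Hence $[L_\gamma]$ annihilates $W_{2n-2}$, that is, $[L_\gamma]\in W_1$.

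By (\ref{eq:period}), the classes for two independent values of $\gamma$ form a basis of $W$. The limit period then identifies $W$ with $(2\pi i)^{n-1}\Lambda\otimes\Q$. So the classes $[L_\gamma]$ span the lines of $W$, one line for each pair $\pm\gamma$. Proposition \ref{prop:twin} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Now $r=n$, and each $\overline V$ is toric. Repeat Sections \ref{sec:con} and \ref{sec:twin} with $E$ a point, with $P_V^0$, $\Xi_V$ and $\Xi_G$ empty, and with $B=Q$. The sign of the residue excludes $G'=G$. No mollification is needed, since the moment maps are charts on $Q^\reg$. The discriminant is the image of the faces of codimension two. A regular fiber lies over an open orbit $T_V$, and $H^n(T_V)$ has weight $2n$. So its class lies in $W_0=\im N^n$. The class is nonzero, because its limit period is $\pm(2\pi i)^n$.
\end{proof}

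\section{Family Floer theory and mirror transformation}\label{sec:floer}
Let $\pi:Y_0\to B_0$ be a Lagrangian torus bundle, and let $\mathbb K$ be the Novikov field. A \textit{chart} is a set $U=\pi^{-1}(O)\cong O\times T^n$, where $O$ is convex in action coordinates. Its rigid analytic dual is $U^\vee=\mathrm{val}^{-1}(O)\subset(\mathbb K^*)^n$. As in \cite[Section 3]{ll}, we form family Floer modules \cite{ab} inside each chart, regarded as a subset of $T^*T^n$. We do this separately for each connected component of a Lagrangian.

\begin{theorem}\label{thm:converse}
Suppose that the fibers of a continuous map $\pi_\star$ on $Y_0$ form a smooth Lagrangian foliation, whose tangent spaces meet those of the fibers of $\pi$ in dimension $n-d$.
\begin{itemize}
\item[(1)] There is a local system of rank $n-d$ sublattices of $H_1(\pi^{-1}(b),\Z)$, for $b\in B_0$, whose subtori preserve the fibers of $\pi_\star$.
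\item[(2)] Let $x_1,\dots,x_{n-d}$ be the coordinates on $U^\vee$ given by a basis of this sublattice. Let $L_\star$ be a component of a fiber of $\pi_\star|_U$, with a rank one unitary local system. Then its family Floer cohomology sheaf is a line bundle, in a single degree, on a fiber of $(x_1,\dots,x_{n-d})$.
\end{itemize}
\end{theorem}
\begin{proof}
The map $\pi|_{L_\star}$ has constant rank $d$. Locally its image is a submanifold $D\subset O$. Since $L_\star$ is Lagrangian, the tangent space of $L_\star\cap\pi^{-1}(b)$ is the conormal space of $D$ at $b$. So each component of this intersection is a compact affine subspace of $T^n$, that is, a coset of a subtorus. The intersection of the two tangent distributions is therefore a rational subspace at each point of $U$. It varies continuously, so it is constant. This proves (1).

Choose action coordinates $\mu_1,\dots,\mu_n$ so that the first $n-d$ generate this subtorus. Those coordinates are constant on $L_\star$. The quotient $L_\star/T^{n-d}$ maps properly, by a local diffeomorphism, to a convex slice of $O$. So it is the graph of the differential of a function. After a fiberwise translation, $L_\star$ is a product of $n-d$ fiber circles and $d$ sections in a product of cylinders.

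A section contributes a free module of rank one. A perturbed circle contributes two generators and two strips, and hence the differential $x_j-s_j$ up to a unit. Here $s_j\in\mathbb K^*$ is determined by the value of $\mu_j$, the holonomy and the Spin structure. For a product almost complex structure, the family Floer complex is thus the Koszul complex of the regular sequence $x_j-s_j$. This proves (2).
\end{proof}

This applies to the fibrations of \cite{ll} wherever they are smooth. Let us apply it to $\pi_\gamma$ and $\pi_{\gamma_\star}$. For a small convex set $O'$ around a general point of $P_V$, the set $O'\times S_\gamma$ avoids $\Delta_\gamma$. The action coordinates $\mu_1,\dots,\mu_{n-1}$ are single valued on it. Going once around $S_\gamma$ adds the area of the reduced elliptic curve to the last action coordinate. So the uncorrected mirror of this region is fibered by $(x_1,\dots,x_{n-1})$, and the fibers are Tate curves $\mathbb K^*/\mathbf q^\Z$, with $\mathrm{val}\,\mathbf q$ equal to that area. A fiber of $\pi_{\gamma_\star}$ over $O'$ has $|\gamma\cdot\gamma_\star|$ components in each small chart that it meets, all with the same constants $s_j$. Its local sheaves are therefore locally free of rank $|\gamma\cdot\gamma_\star|$ on one of these Tate curves. In this sense the twin fibration is induced by an elliptic fibration of the uncorrected mirror.

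\section{Applications}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:app}(1)]
Let the degrees be $d_1,\dots,d_l$, so that $\sum(d_i-1)=n+1$. Choose integers $1\leq k_i\leq d_i$ with $\sum(k_i-1)=n-1$. Consider the family
\[f_{i1}\cdots f_{ik_i}=t\,g_i,\qquad1\leq i\leq l,\]
where the $f_{ij}$ and $g_i$ are general forms and both sides have degree $d_i$. Along $t=0$ the total space is toroidal, with boundary $\{t\prod g_i=0\}$. So the central fiber is an lc boundary, and the log canonical class is trivial. The lc places are the toroidal valuations with $v(g_i)=0$ for all $i$. They form the cone over a product of simplices of dimensions $k_i-1$. Hence $r=n-1$, and Theorem \ref{thm:main} applies by Lemma \ref{lem:hodge}. All smooth complete intersections with the same degrees are symplectomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:app}(2)]
A Lagrangian torus has self-intersection zero, and $\omega$ vanishes on it. Two tori that meet cleanly in circles have intersection number zero. So the condition is necessary.

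Conversely, an isotropic plane $J\subset[\omega]^\perp$ defines a boundary curve of the period domain of polarized K3 surfaces. A general algebraic arc approaching the corresponding cusp gives, after a finite base change, a type II degeneration with $N^2=0$ and $\im N=J$ \cite{sc}. The periods of smooth polarized surfaces form the complement of a locally finite union of hyperplanes in the domain, and this complement is connected. By Moser's theorem, $Y$ is therefore symplectomorphic to a fiber of the degeneration, compatibly with the markings. Now apply Theorem \ref{thm:main}.

Suppose finally that one of the two fibrations is almost toric over $S^2$, with only nodal singularities. There are $24$ nodes, and their monodromies are positive Dehn twists with product the identity. By Theorem \ref{thm:converse}(1), these twists preserve a common line in $H_1(T^2,\Q)$. The only line that a Dehn twist preserves is the line of its vanishing cycle. So the product is the $24$th power of a single twist, which is not the identity.
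\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ab} M. Abouzaid, \textit{Family Floer cohomology and mirror symmetry}, Proc. ICM Seoul 2014.
\bibitem{aak} M. Abouzaid, D. Auroux, L. Katzarkov, \textit{Lagrangian fibrations on blowups of toric varieties and mirror symmetry for hypersurfaces}, Publ. Math. IH\'ES 123 (2016).
\bibitem{ah} K. Altmann, J. Hausen, \textit{Polyhedral divisors and algebraic torus actions}, Math. Ann. 334 (2006).
\bibitem{bchm} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \textit{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
\bibitem{bl} H. Blum, Y. Liu, \textit{Valuative independence for Calabi-Yau varieties}, arXiv:2604.27890.
\bibitem{bfj} S. Boucksom, C. Favre, M. Jonsson, \textit{Singular semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom. 25 (2016).
\bibitem{bj} S. Boucksom, M. Jonsson, \textit{Tropical and non-Archimedean limits of degenerating families of volume forms}, J. \'Ec. polytech. Math. 4 (2017).
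\bibitem{br} G. Brumfiel, \textit{Quotient spaces for semialgebraic equivalence relations}, Math. Z. 195 (1987).
\bibitem{cg} P. Chakravarthy, Y. Groman, \textit{Almost toric fibrations on K3 surfaces via degenerations}, arXiv:2502.04304.
\bibitem{do} I. Dolgachev, \textit{Mirror symmetry for lattice polarized K3 surfaces}, J. Math. Sci. 81 (1996).
\bibitem{dht} C. Doran, A. Harder, A. Thompson, \textit{Mirror symmetry, Tyurin degenerations and fibrations on Calabi-Yau manifolds}, arXiv:1601.08110.
\bibitem{em} J. Evans, M. Mauri, \textit{Constructing local models for Lagrangian torus fibrations}, arXiv:1905.09229.
\bibitem{fp} J. Fern\'andez de Bobadilla, T. Pe\l ka, \textit{Fibrations by Lagrangian tori for maximal Calabi-Yau degenerations and beyond}, arXiv:2312.13248.
\bibitem{fu} O. Fujino, \textit{Semi-stable minimal model program for varieties with trivial canonical divisor}, Proc. Japan Acad. Ser. A 87 (2011).
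\bibitem{go} E. Goldstein, \textit{Calibrated fibrations on noncompact manifolds via group actions}, Duke Math. J. 110 (2001).
\bibitem{gr} M. Gross, \textit{Examples of special Lagrangian fibrations}, in Symplectic geometry and mirror symmetry, World Scientific, 2001.
\bibitem{hk} M. Harada, K. Kaveh, \textit{Integrable systems, toric degenerations and Okounkov bodies}, Invent. Math. 202 (2015).
\bibitem{is} N. Ilten, H. S\"u\ss, \textit{Polarized complexity-1 $T$-varieties}, Michigan Math. J. 60 (2011).
\bibitem{ko13} J. Koll\'ar, \textit{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem{ko23} J. Koll\'ar, \textit{Families of varieties of general type}, Cambridge Univ. Press, 2023.
\bibitem{ll} N. C. Leung, Y. Li, \textit{Twin Lagrangian fibrations in mirror symmetry}, arXiv:1506.04625.
\bibitem{ly} N. C. Leung, S.-T. Yau, \textit{Mirror symmetry of Fourier-Mukai transformation for elliptic Calabi-Yau manifolds}, in The many facets of geometry, Oxford Univ. Press, 2010.
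\bibitem{li} Yang Li, \textit{Valuative independence and metric SYZ conjecture}, arXiv:2605.00516.
\bibitem{mo} D. Morrison, \textit{Compactifications of moduli spaces inspired by mirror symmetry}, Ast\'erisque 218 (1993).
\bibitem{nx} J. Nicaise, C. Xu, \textit{The essential skeleton of a degeneration of algebraic varieties}, Amer. J. Math. 138 (2016).
\bibitem{ru} W.-D. Ruan, \textit{Lagrangian torus fibration of quintic Calabi-Yau hypersurfaces I: Fermat quintic case}, AMS/IP Stud. Adv. Math. 23 (2001).
\bibitem{sa} M. Saito, \textit{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem{sc} F. Scattone, \textit{On the compactification of moduli spaces for algebraic K3 surfaces}, Mem. Amer. Math. Soc. 70 (1987).
\bibitem{sch} W. Schmid, \textit{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).
\bibitem{syz} A. Strominger, S.-T. Yau, E. Zaslow, \textit{Mirror symmetry is $T$-duality}, Nuclear Phys. B 479 (1996).
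\bibitem{tmz} M. F. Tehrani, M. McLean, A. Zinger, \textit{Normal crossings singularities for symplectic topology}, Adv. Math. 339 (2018).
\bibitem{xz} C. Xu, Z. Zhuang, \textit{Stable degenerations of singularities}, J. Amer. Math. Soc. 38 (2025).
\end{thebibliography}
\end{document}
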